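# One-dimensional symmetry for fully nonlinear Allen–Cahn equations up to dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Silva and Savin proved that bounded monotone solutions of $F(D^2u)=f(u)$ in $\mathbb R^2$ are one-dimensional. We extend this to the optimal range $n\le 8$, for solutions with limits $\pm1$ or, more generally, with one-dimensional limits. We need one additional condition on $F$. It is vacuous for $n=2$, and every rotationally invariant $C^{1,1}$ operator satisfies it. The main step holds in all dimensions: although the equation has no variational structure, the blow-downs of the zero set minimize area.

## 1. Introduction

We study viscosity solutions of
$$F(D^2u)=f(u)\ \text{ in }\mathbb R^n,\qquad |u|\le1,\qquad u_{x_n}>0. \tag{1.1}$$
We use the following hypotheses from De Silva–Savin [DS].

* **(H1)** $F$ is uniformly elliptic with constants $\lambda<\Lambda$, and $F(0)=0$.
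* **(H2)** $f\in C^1([-1,1])$, $f(\pm1)=0$ and $f'(\pm1)>0$.
* **(H3)** There is an increasing $g\in C^2(\mathbb R)$, with $g(\pm\infty)=\pm1$ and $g(0)=0$, such that $g(x\cdot\xi)$ solves the equation for every unit vector $\xi$.

(The sign of $f'(1)$ is misprinted in the arXiv version of [DS]; the model is $f=u^3-u$.) We call the functions $g(x\cdot\xi+a)$ *planar fronts*, and we write $u^\pm=\lim_{x_n\to\pm\infty}u$.

### Previous results

For $\Delta u=u^3-u$, De Giorgi conjectured that solutions of (1.1) are one-dimensional when $n\le8$. This was proved by Ghoussoub–Gui [GG] for $n=2$, by Ambrosio–Cabré [AC] for $n=3$, and by Savin [S1] for $n\le8$ when $u^\pm\equiv\pm1$. Farina–Valdinoci [FV] weakened the condition on $u^\pm$. Del Pino–Kowalczyk–Wei [DKW] found counterexamples with $u^\pm\equiv\pm1$ for $n\ge9$.

The recent preprints [CFFFS, LLWWWW] remove the condition on $u^\pm$ for $n=4$, and its removal for $n\le8$ has been announced; see [Fa] for the status. An anisotropic version in $\mathbb R^4$ is treated in [CLL]. All these results concern variational equations.

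For fully nonlinear equations, the best results I know of are the following.

* De Silva and Savin [DS] proved one-dimensional symmetry for $n=2$ under (H1)–(H3), when $f$ has one zero in $(-1,1)$.
* Savin [S2] proved it in higher dimensions when $u^\pm\equiv\pm1$ and the zero set is *assumed* to be Lipschitz, flat, or bounded on one side by a hyperplane. See also [BD] for solutions with uniform limits.

### New results

We make no geometric assumption on the level sets. We add one hypothesis on $F$.

* **(H4)** There is $C_0$ such that $|F(P+Y)-F(P)|\le C_0|Y|^2$ whenever $P=g''(t)\,\xi\otimes\xi$ with $|\xi|=1$, and $Y$ is symmetric with $Y\xi=0$ and $\operatorname{tr}Y=0$.

For $n=2$ such a $Y$ is zero, so (H4) always holds. In any dimension, (H4) holds if $F\in C^{1,1}_{\rm loc}$ is invariant under orthogonal conjugation. Indeed, the restriction of $DF(P)$ to symmetric matrices on $\xi^\perp$ is then $O(n-1)$-invariant, hence a multiple of the trace. No convexity is needed. For example, (H1)–(H4) hold for
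$$\Delta u+\operatorname{tr}\arctan (D^2u)=u^3-u .$$

**Theorem 1.** *Let $2\le n\le8$, assume (H1)–(H4), and let $u$ solve (1.1). Suppose that either*

*(a) $u^\pm\equiv\pm1$ (pointwise limits), or*

*(b) $f$ has exactly one zero in $(-1,1)$, and each of $u^+,u^-$ depends on at most one Euclidean variable.*

*Then $u$ is a planar front.*

For $n=2$ the condition on $u^\pm$ in (b) is automatic. Thus the main theorem of [DS] is exactly the case $n=2$ of Theorem 1(b). By [DKW], the range $n\le8$ is optimal.

**Theorem 2.** *Let $n\ge2$ be arbitrary, and keep the other hypotheses of Theorem 1.*

*(i) Let $z_k\in\mathbb R^n$ and $R_k\to\infty$. Along a subsequence, $u(z_k+R_k\,\cdot)$ converges locally uniformly to $-1$ in $E$ and to $1$ in $\mathbb R^n\setminus\overline E$, where $E$ is an open, locally perimeter-minimizing set (possibly $\emptyset$ or $\mathbb R^n$).*

*(ii) If one such limit with $z_k\equiv0$ is a half-space, then $u$ is a planar front.*

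For $n\ge3$ we do not remove the hypothesis on $u^\pm$, and (H4) excludes the Pucci operators.

### Method

Without an energy there is no a priori area bound, so the rescaled zero sets might fill an open set. In §3 we build an almost superharmonic approximation of the distance to the zero set. Its superlevel sets almost minimize perimeter among outward variations. In §4 we deduce that the zero set is a single flat sheet of size $r^\beta$ wherever a ball of radius $r$ touches it. A pigeonhole argument over scales (§5) then shows that the two phases fill space. Each is outward minimizing, so both are minimizing.

Several ingredients are borrowed. The modified profile of §3, and the idea that a touching ball on one side produces a ball on the other, come from [DS]. The substitution $g^{-1}(u)$ and its inf-convolution go back to work on front propagation [BBS, BSS]. Distance functions to minimal surfaces are used in [CCo], and our form of outward minimality appears in [DL]. Section 6 follows Savin's scheme of overlapping contact sets and compactness [S1, S3].

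## 2. Barriers

Constants $C,c>0$ depend only on the data in (H1)–(H4), and $\mathcal M^\pm$ are the Pucci operators. Solutions satisfy uniform local $C^{1,\alpha}$ estimates [CC], and strict monotonicity gives $|u|<1$. Put $\Sigma=\{u=0\}$ and $\langle x\rangle=\sqrt{1+|x|^2}$.

The hypotheses are preserved by rigid motions. They are also preserved on replacing $u,F,f,g$ by $-u$, $-F(-\,\cdot)$, $-f(-\,\cdot)$, $-g(-\,\cdot)$. We therefore call the direction of monotonicity $e$, and choose coordinates $x=(x',x_n)$ freely. Every statement about $u$ has a counterpart for $-u$.

Define $W\in C^{1,1}([-1,1])$ by $W(-1)=0$ and $F(W'(s)\,e_1\otimes e_1)=f(s)$. Then $W'$ has the sign of $f$ and is comparable to it, and $g''=W'(g)$. ODE uniqueness gives $g'=\sqrt{2W(g)}>0$. Hence $W(s)\asymp(1-|s|)^2$, and
$$F(W'(s)\,\xi\otimes\xi)=f(s)\qquad(|\xi|=1,\ |s|\le1), \tag{2.1}$$
$$|g''|\le Cg',\qquad ce^{-C|t|}\le g'(t)\asymp1-|g(t)|\le Ce^{-c|t|}. \tag{2.2}$$

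We work under the following assumption.

* **(A)** $u^-$ is $-1$ or a planar front, and $u^+$ is $1$ or a planar front.

It holds in case (a). We verify it in case (b) after Lemma 2.3. It implies that each of $\{u<0\}$ and $\{u>0\}$ contains arbitrarily large balls.

A $C^2$ function $V>-1$ is a *strict supersolution* if $F(D^2V)<f(V)$ wherever $V<1$.

**Lemma 2.1.** *Let $\Omega$ be bounded and open. Let $V>-1$ be continuous on $\overline\Omega$ and a strict supersolution in $\Omega$. If $u\le V$ on $\partial\Omega$, then $u\le V$ in $\Omega$.*

*Proof.* No solution with values in $(-1,1)$ can touch $V$ from below in $\Omega$. We first claim that $u^-<V$ on $\overline\Omega$. This is clear if $u^-\equiv-1$. If $u^-=g(x\cdot\xi+a)$, slide $g(x\cdot\xi+a-\tau)$ from $\tau=\infty$ to $\tau=0$. These functions lie strictly below $V$ on $\partial\Omega$, so there is no first contact.

It follows that $u(\cdot-\tau e)<V$ on $\overline\Omega$ for large $\tau$. For every $\tau>0$ the strict inequality holds on $\partial\Omega$. So there is again no first contact as $\tau\downarrow0$. ∎

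Fix $A$ with $2|g''|\le(A-1)g'$. Let $\theta_0(t)=1-e^{-A|t|}$, and let $\theta_1:\mathbb R\to[0,1]$ be smooth and equal to $\theta_0$ for $|t|\ge1$.

**Lemma 2.2.** *There are $\epsilon,\kappa\in(0,1)$ with the following property. Let $t(x),\eta(x)$ be smooth, with*
$$|\nabla t|\le2,\qquad0<\eta\le\kappa,\qquad|\nabla\eta|+|D^2\eta|\le\kappa\eta .$$
*For $i\in\{0,1\}$ put $s=t+\eta\,\theta_i(t)$ and $V=g(s)+\epsilon\eta$. Then $g(t)+\epsilon\eta\le V\le g(t)+C\eta$. At points where $V<1$, and where $t\ne0$ if $i=0$,*
$$F(D^2V)-f(V)\le-c\eta+g'(s)\Big[a\,\mathcal M^+(D^2t)+C\omega+iC\eta\,\mathbf 1_{\{|t|<1\}}\Big]. \tag{2.3}$$
*Here $\omega=\big||\nabla t|^2-1\big|$ and $a=1+\eta\theta_i'(t)\in[\frac12,2]$.*

*Proof.* The bounds on $V$ are clear. Write $\nabla t=|\nabla t|\nu$ with $|\nu|=1$. With $g',g''$ evaluated at $s$, differentiation gives
$$D^2V=\big[g''+\eta(2\theta_i'g''+\theta_i''g')\big]\nu\otimes\nu+ag'D^2t+O(\kappa\eta+g'\omega).$$
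If $i=0$ or $|t|\ge1$, then $2\theta_i'g''+\theta_i''g'\le-Ae^{-A|t|}g'$. By (H1) and (H3),
$$F(D^2V)-f(g(s))\le-\lambda Ae^{-A|t|}g'\eta+ag'\mathcal M^+(D^2t)+Cg'\omega+C\kappa\eta .$$
By (H2) there is $t_1$ such that $f(g(s))-f(V)\le-c\epsilon\eta$ for $|t|\ge t_1$ and all small $\kappa$. For $|t|\le t_1$ this difference is at most $C\epsilon\eta$, which is absorbed by half of the first term on the right if $\epsilon$ is small. Now take $\kappa\ll\epsilon$.

If $i=1$ and $|t|<1$, the terms not involving $D^2t$ or $\omega$ are $O(\eta)$, and $g'(s)\ge c$. So (2.3) holds in this case too. ∎

**Lemma 2.3.** *Let $r,T\ge C$.*

*(i) If $u\le0$ in $B_r(y)$, then $u(x)\le g(|x-y|-r)+C/r$ for all $x$.*

*(ii) If $u\le0$ in $B_T\cap\{x_n<0\}$, then $u\le g(x_n)+e^{-cT}$ in $B_{T/4}$.*

*Proof.* (i) Let $y=0$. Use Lemma 2.2 with $i=0$, $t=\langle x\rangle-r$ and $\eta=M/r$. We have $\omega+|D^2t|\le C/\langle x\rangle$ and $e^{-c|t|}/\langle x\rangle\le C/r$. So for a large constant $M$, the function $V$ is a strict supersolution in $\{t\ne0\}$.

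We have $u\le0<V$ on $\{t=0\}$, and $V>1$ near infinity. Lemma 2.1, applied on each side of $\{t=0\}$, gives $u\le g(t)+C/r$. Finally, $g(t)-g(|x|-r)\le Ce^{-c|t|}/\langle x\rangle\le C/r$.

(ii) First, $u(x)\le g(x_n)+C/T$ on $\overline B_{T/2}$. To see this, apply (i) with $r=T/8$, taking $y=(x',-r)$ if $x_n\ge-r$ and $y=x$ otherwise.

Now take $i=0$, $t=x_n$ and $\eta=\kappa\exp\big(\kappa'(\langle x\rangle-\langle T/2\rangle)\big)$, with $\kappa'$ a small constant. On $\partial B_{T/2}$ we have $V\ge g(x_n)+\epsilon\kappa\ge u$. On $\{x_n=0\}$ we have $V>0\ge u$. Lemma 2.1 in the two half-balls gives $u\le g(x_n)+C\eta$. ∎

**Case (b) implies (A).** The limits $u^-<u^+$ solve the equation. By (2.1), their profiles solve $v''=W'(v)$. The function $W$ first increases and then decreases. So each limit is $\pm1$, a planar front, or a periodic (possibly constant) function whose range is an interval $\{W\ge c\}$ with $c>0$.

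Suppose $u^+$ is of the last type, with maximum $m<1$. Then $u^-$ is not a front. Nor is it of the last type, since two such functions have nested ranges and attain their extrema, and so cannot be strictly ordered. Hence $u^-\equiv-1$.

The proofs of Lemmas 2.1 and 2.3(i) used only the condition on $u^-$. After translating $g$, they work with the level $m$ in place of $0$. Since $u\le m$ everywhere, letting $r\to\infty$ gives $u\le-1$, a contradiction. Thus $u^+$ is $1$ or a front. The argument for $u^-$ is symmetric.

The next lemma propagates a near contact along a sheet of polynomial size.

**Lemma 2.4.** *There is $b\in(0,1)$ such that the following holds for $L\ge C$ and $\ell=L^b$. Suppose $u\le0$ in $\{|x'|<L,\ -\log L<x_n<-1/L\}$ and $u(0)\ge0$. Then, in the cylinder $\{|x'|\le\ell,\ |x_n|\le\log\ell\}$, we have $u>0$ where $x_n\ge1/\ell$, and $u<0$ where $x_n\le-1/\ell$.*

*Proof.* Let $T=\frac1{10}\log L$. By Lemma 2.3(ii),
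$$u\le g(x_n)+\alpha\quad\text{in }Q=\{|x'|\le L/2,\ |x_n|\le T\},\qquad\alpha=L^{-c}.$$
In $Q$, the function $v=g(x_n)+2\alpha-u$ satisfies $v\ge\alpha$ and $|g(x_n)-u|\le3v$. Hence $\mathcal M^-(D^2v)\le Cv$ and $\mathcal M^+(D^2v)\ge-Cv$. The Harnack inequality gives
$$v(x)\le Ce^{C|x-y|}v(y) \tag{2.4}$$
for $x,y\in Q$ at distance at least $1$ from $\partial Q$. (To remove the zero-order terms, apply [CC, Theorem 4.3] to $v(x)\cosh(kz_1)\cos(kz_2)$ with $k$ large.) Also $v(0)\le2\alpha$.

We claim that $v(z',0)\le\sqrt\alpha$ for $|z'|\le\ell$. Suppose this fails at $z'$. Use Lemma 2.2 with $i=1$ and
$$q=(k_0^2+|x'-z'|^2)^{1/2},\qquad\mu=\alpha^{2/3},\qquad\varphi=\mu\big(q^{-m}-(4\ell)^{-m}\big),$$
$$t=x_n-\varphi,\qquad\eta=M\mu q^{-m-3}.$$
We choose large constants $m,k_0,M,k_1$ in this order, then $b$ small, then $L$ large.

Choose $m$ so that $\mathcal M^-(D^2q^{-m})\ge q^{-m-2}$ for $q\ge2k_0$; this choice does not depend on $k_0$. Choose $k_0$ so that $|\nabla\eta|+|D^2\eta|\le\kappa\eta$. Since $\omega\le C\mu^2q^{-2m-2}$, the quantity $a\mathcal M^+(D^2t)+C\omega$ is at most $C\mu q^{-m-2}$ everywhere, and at most $-\frac14\mu q^{-m-2}$ for $q\ge2k_0$.

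If $M\gg k_0$, the right side of (2.3) is therefore negative wherever $|t|\ge1$. If $k_1\gg M$, it is also negative wherever $q\ge k_1$. So $V$ is a strict supersolution in
$$\Omega=\{q<4\ell,\ |x_n|<T\}\setminus Q_0,\qquad Q_0=\{q\le k_1,\ |x_n|\le2\}.$$

On $Q_0$, (2.4) gives $v\ge c\sqrt\alpha$. Hence $0\notin Q_0$, and $u\le g(x_n)-C\mu\le V$ on $Q_0$. On the outer boundary of $\Omega$, either $\varphi=0$ or $|x_n|=T$. There
$$V\ge g(x_n)-C\mu e^{-cT}+c\mu\ell^{-m-3}\ge g(x_n)+\alpha\ge u,$$
provided $b$ is small. By Lemma 2.1, $u(0)\le V(0)$. But $k_1\le q(0)\le2\ell$, so
$$V(0)\le-c\mu q(0)^{-m}+CM\mu q(0)^{-m-3}<0 .$$
This contradicts $u(0)\ge0$ and proves the claim.

The claim and (2.4) give $|u-g(x_n)|\le C\ell^C\sqrt\alpha\le\ell^{-2}$ in the stated cylinder, if $b$ is small. Since $g'(0)>0$, the lemma follows. ∎

## 3. An almost superharmonic distance function

Fix a smooth, odd, nondecreasing $\chi$ with $\chi=1$ on $[\frac12,\infty)$. For small $\delta>0$ let $W_\delta=W+\delta\chi$. This function has a unique zero $s_\delta$, with $1+s_\delta\asymp\sqrt\delta$, and it is positive on $(s_\delta,1]$. Put
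$$\Phi_\delta(s)=\int_0^s(2W_\delta)^{-1/2},\qquad s_\delta\le s\le1 .$$
We have $W_\delta\ge c\big((1+s)^2-(1+s_\delta)^2\big)$ on $[s_\delta,0]$, and $W_\delta\ge c\big((1-s)^2+\delta\big)$ on $[0,1]$. These bounds and the sign of $\chi$ give
$$|\Phi_\delta|\le C\log(1/\delta),\qquad\Phi_\delta\le g^{-1}. \tag{3.1}$$
The inverse $g_\delta$ of $\Phi_\delta$ is $C^2$ in the interior of its domain, where
$$0<g_\delta'\le C,\qquad g_\delta''=W'(g_\delta)+\delta\chi'(g_\delta)\le W'(g_\delta)+C\delta g_\delta'. \tag{3.2}$$

Let $w=\Phi_\delta(u)$ on the closed set $S=\{u\ge s_\delta\}$, and define
$$\rho(y)=\min_{x\in S}\big(|x-y|-w(x)\big),\qquad d(y)=\operatorname{dist}(y,\{u\ge0\}).$$
The function $\rho$ is 1-Lipschitz and nonincreasing in the direction $e$. We call a minimizing point $x$ a *foot* of $y$.

Let $\sigma=C_1\log(1/\delta)$, where $C_1$ is a large fixed constant; in particular $|w|\le\sigma/10$. Let $U=\{\rho>\sigma\}$. For a foot $x$ of $y\in U$ we write
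$$\ell=|x-y|=\rho(y)+w(x)\ge\tfrac9{10}\sigma,\qquad\nu=(x-y)/\ell .$$

**Lemma 3.1.** *We have $d-\sigma\le\rho\le d$. If $x$ is a foot of $y\in U$, there is a point $p$ with $|p-(y+\rho(y)\nu)|\le2\sigma$ and*
$$u(p)\ge0,\qquad|p-y|\le\rho(y)+\delta+\sigma^2/\rho(y). \tag{3.3}$$

*Proof.* Since $w\ge0$ where $u\ge0$, we have $\rho\le d$. If $d(x)>\sigma/2$, then Lemma 2.3(ii) gives $u(x)\le-1+Ce^{-c\sigma}<s_\delta$. So $d\le\sigma/2$ on $S$, and $\rho\ge d-\sigma$ follows.

Let $\bar x=y+(\rho(y)+\delta)\nu$, so that $x=\bar x+(w(x)-\delta)\nu$. Suppose $u<0$ in the half-ball $B_\sigma(\bar x)\cap\{z:(z-\bar x)\cdot\nu<0\}$. By (3.1) and Lemma 2.3(ii),
$$g(w(x))\le u(x)\le g(w(x)-\delta)+e^{-c\sigma}.$$
By (2.2) and (3.1), $g(w(x))-g(w(x)-\delta)\ge\delta^C$, with $C$ independent of $C_1$. This is a contradiction for large $C_1$. Hence the half-ball contains a point $p$ with $u(p)\ge0$. It satisfies $|p-y|^2\le(\rho(y)+\delta)^2+\sigma^2$. ∎

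The next lemma is the only place where (H4) is used.

**Lemma 3.2.** *In $U$, the function $\rho$ is locally semiconcave and $|\nabla\rho|=1$ a.e. On each compact subset of $U$, $\partial_e\rho$ is a.e. bounded above by a negative constant. At each point of $U$ where $\rho$ has a second-order expansion,*
$$\Delta\rho\le\Delta\rho-\langle D^2\rho\,\nabla\rho,\nabla\rho\rangle\le C\delta. \tag{3.4}$$
*In particular $\Delta\rho\le C\delta$ in $U$ in the sense of distributions.*

*Proof.* Locally in $U$, $\rho$ is a minimum of cones whose vertices are at distance at least $\sigma/2$. So it is locally semiconcave.

Let $x$ be a foot of $y\in U$. Then $w\le|\cdot-y|-\rho(y)$ on $S$, with equality at $x$. If $u(x)=s_\delta$, then $w$ would have infinite slope at $x$ in the direction $e$, because $\partial_eu>0$ and $\Phi_\delta'(s_\delta+)=\infty$. Hence $u(x)>s_\delta$. It follows that $\nabla w(x)=\nu$, and so $\nu=\nabla u(x)/|\nabla u(x)|$.

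The cone $|\cdot-x|-w(x)$ touches $\rho$ from above at $y$. So $\nabla\rho(y)=-\nu$ whenever the gradient exists. Feet of points in a compact set remain bounded. This proves the first-order assertions.

Now let $\phi\in C^2$ touch $\rho$ from below at $y$. Then $\nabla\phi(y)=-\nu$ and $D^2\phi(y)\le(I-\nu\otimes\nu)/\ell$. In particular $\phi_{\nu\nu}(y)\le0$. Let $Y$ be the restriction of the form $D^2\phi(y)$ to $\nu^\perp$. It suffices to prove that $\operatorname{tr}Y\le C\delta$. After subtracting an arbitrarily small multiple of $|\cdot-y|^2$ from $\phi$, we may assume $Y<I/\ell$.

Let $B=(I-\ell Y)^{-1}$ on $\nu^\perp$. For $z=x+\xi+\tau\nu$ near $x$, with $\xi\perp\nu$, we have
$$w(z)\le\psi(z):=|z-y-B\xi|-\phi(y+B\xi).$$
Since $I-B=-\ell YB$, Taylor expansion gives
$$\psi(z)=w(x)+\tau-\tfrac12\langle N\xi,\xi\rangle+o(|z-x|^2),\qquad N=Y(I-\ell Y)^{-1}.$$
Extend $N$ by $N\nu=0$. The function $g_\delta\circ\psi$ touches $u$ from above at $x$. Put $a=g_\delta'(w(x))$ and $P=W'(u(x))\,\nu\otimes\nu$. The equation, (2.1) and (3.2) yield
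$$F(P-aN)-F(P)\ge-C\delta a. \tag{3.5}$$
Thus $\lambda\operatorname{tr}N^+\le\Lambda\operatorname{tr}N^-+C\delta$. The eigenvalues $k_i$ of $N$ on $\nu^\perp$ exceed $-1/\ell$. Therefore $|N|\le C(\ell^{-1}+\delta)$.

If $\operatorname{tr}N\ge0$, split $N$ into its trace-free part on $\nu^\perp$ and a multiple of $I-\nu\otimes\nu$. By (H1) and (H4),
$$F(P-aN)-F(P)\le C_0a^2|N|^2-\lambda a\operatorname{tr}N .$$
So in every case (3.5) gives $\operatorname{tr}N\le C\delta+C|N|^2$. Finally,
$$\operatorname{tr}Y=\sum_i\frac{k_i}{1+\ell k_i}=\operatorname{tr}N-\sum_i\frac{k_i^2}{\ell^{-1}+k_i}\le C\delta+\Big(C-\frac{c}{\ell^{-1}+\delta}\Big)|N|^2 .$$
The last bracket is negative for small $\delta$, since $\ell\ge\frac9{10}\sigma$. ∎

From now on $P(\cdot)$ denotes perimeter. For $a\ge\sigma$ let $K_a=\{\rho>a\}$, which is a subset of $\{u<0\}$.

**Lemma 3.3.** *For every bounded set $G$ of finite perimeter,*
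$$P(K_a\cap G)\le P(G)+C\delta\,|G\setminus K_a|. \tag{3.6}$$
*Consequently, for $r\le c/\delta$,*
$$P(K_a;B_r(z))\le Cr^{n-1},\qquad|\{a\le\rho\le a+1\}\cap B_r(z)|\le Cr^{n-1}\quad(a>\sigma\text{ in the second bound}), \tag{3.7}$$
$$|B_r(z)\setminus K_a|\ge cr^n\quad\text{if }u(z)\ge0. \tag{3.8}$$

*Proof.* By lower semicontinuity it suffices to prove (3.6) for a.e. $a>\sigma$. By Alexandrov's theorem and the coarea formula, we may therefore assume that (3.4) holds $\mathcal H^{n-1}$-a.e. on $\{\rho=a\}$.

Take $e=e_n$. Then $K=K_a$ is the subgraph of a function $\gamma:O\to(-\infty,\infty]$, where $O\subset\mathbb R^{n-1}$ is the projection of $K$. The open set $O$ is convex. Indeed, if $u^-\equiv-1$, then $O=\mathbb R^{n-1}$. If $u^-$ is a front, then $\rho(\cdot-\tau e)$ increases, as $\tau\to\infty$, to the function $\rho$ constructed from $u^-$; this holds because the feet stay bounded. That function is a monotone function of one variable, so $O$ is a half-space.

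Intersecting $G$ with a convex set does not increase its perimeter. Exhausting $O$ by convex sets, we may assume $G\Subset\Omega\Subset O\times(-\infty,M)$ for some open $\Omega$ and some $M$.

By Lemma 3.2, $\gamma$ is continuous, and it is locally Lipschitz where finite. At a point $y$ of the graph, the ball $B_\ell(x)$ about a foot is disjoint from $K$. Its radius and $\nu\cdot e$ are locally bounded below. So $\gamma$ is locally semiconcave where finite. Replace $\gamma$ by $\min(\gamma,M)$, which does not change $K\cap\Omega$. By (3.4),
$$H[\gamma]:=\operatorname{div}\frac{\nabla\gamma}{\sqrt{1+|\nabla\gamma|^2}}\le C\delta\qquad\text{pointwise a.e.}$$

Let $\gamma_j$ be mollifications of $\gamma$. The functions $H[\gamma_j]$ are locally uniformly bounded above and converge a.e. to $H[\gamma]$. The unit vector fields $X_j=(-\nabla\gamma_j,1)/\sqrt{1+|\nabla\gamma_j|^2}$ have divergence $-H[\gamma_j]$. The divergence theorem gives
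$$P(K\cup G;\Omega)\ge\int_{\partial K\cap\Omega}X_j\cdot\nu_K\,d\mathcal H^{n-1}-\int_{G\setminus K}H[\gamma_j]\,dx .$$
By Fatou's lemma, $P(K\cup G;\Omega)\ge P(K;\Omega)-C\delta|G\setminus K|$. Now (3.6) follows from the submodularity inequality
$$P(K\cup G;\Omega)+P(K\cap G;\Omega)\le P(K;\Omega)+P(G;\Omega).$$

Taking $G=B_r(z)$ and using the coarea formula gives (3.7). For (3.8), let $m(r)=|B_r(z)\setminus K_a|$. This is positive for $r>0$, since $\rho(z)\le0$. For a.e. $r$, (3.6) gives $P(K_a;B_r(z))\le m'+C\delta m$. The isoperimetric inequality then gives $cm^{1-1/n}\le2m'+C\delta m$. For $r\le c/\delta$ we absorb the last term and integrate. ∎

The next lemma is an Alexandrov–Bakelman–Pucci estimate. Let
$$\mathcal S=\{2\sigma\le\rho\le2\sigma+1\}.$$

**Lemma 3.4.** *Let $A\subset\{j\le\rho\le j+1\}$ be compact, with $j\ge3\sigma$. There is a compact set $A^*\subset\mathcal S$ with $|A^*|\ge e^{-C\delta j}|A|$ and the following property. For each $z\in A^*$ there are a point $y\in A$ and a point $p$ satisfying (3.3) such that*
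$$\rho(z)=\rho(y)-|z-y|,\qquad|z-p|\le5\sigma .$$

*Proof.* Let $t=j-2\sigma$. Let $A^*$ consist of all points $z=y+t\nu$, where $y\in A$ and $\nu$ is the direction of a foot $x$ of $y$. This set is compact. We have
$$\rho(y)-|\cdot-y|\le\rho\le|\cdot-x|-w(x),$$
with equalities at $z$. Thus $z\in\mathcal S$, and Lemma 3.1 provides $p$.

Both cones have uniformly bounded Hessians in $B_1(z)$. Hence $\nabla\rho$ exists and is Lipschitz on $A^*$. The map $z\mapsto z+t\nabla\rho(z)$ sends $A^*$ onto $A$. At a.e. point of $A^*$ its differential is $I+tD^2\rho$, which is nonnegative because of the lower cone. So its Jacobian is at most $e^{t\Delta\rho}\le e^{C\delta t}$. The area formula completes the proof. ∎

When both phases are needed, we write $\rho^-,K_a^-,\mathcal S^-$ for the objects above, and $\rho^+,K_a^+,\mathcal S^+$ for those constructed from $-u$.

## 4. A touching ball forces a single flat sheet

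**Proposition 4.1.** *There is $\beta\in(0,\frac14)$ such that the following holds for $r\ge C$. Suppose $u<0$ in $B_r(y)$, $u(p)\ge0$ and $|p-y|\le r+r^{-1/2}$. Let $\nu=(p-y)/|p-y|$. Then, in $B_{r^\beta}(p)$,*
$$u>0\ \text{ where }(x-p)\cdot\nu\ge r^{-\beta},\qquad u<0\ \text{ where }(x-p)\cdot\nu\le-r^{-\beta}.$$

*Proof.* Take $p=0$ and $\nu=e_n$. Put
$$L=r^{1/4},\qquad L_1=L^b,\qquad L_2=L_1^{1/4},\qquad L_3=L_2^b,$$
and take $\beta$ so small that $r^\beta\le L_2$. The set $\{|x'|\le L,\ -L\le x_n\le-1/L\}$ lies in $B_r(y)$. This proves the second assertion. By Lemma 2.4, it also gives
$$u>0\quad\text{in }\{|x'|\le L_1,\ 1/L_1\le x_n\le\log L_1\}. \tag{4.1}$$
Suppose the first assertion fails. We find a second sheet and contradict (3.6).

*The second sheet.* Let $q$ minimize $\Psi(x)=x_n+|x'|^2/L_1$ over $\{u\le0,\ |x'|\le L_1,\ x_n\ge1\}$. By (4.1) and our assumption, this set meets $B_{r^\beta}$. So $\Psi(q)\le2r^\beta$, and
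$$\log L_1<q_n\le2r^\beta,\qquad|q'|\le\sqrt2\,L_1^{5/8}.$$
The vector $\nu'=\nabla\Psi(q)/|\nabla\Psi(q)|$ satisfies $|\nu'-e_n|\le3L_1^{-3/8}$. Hence $(x-q)\cdot\nu'$ and $x_n-q_n$ differ by at most $1$ in $B_{2L_2}(q)$.

Let $x\in B_{2L_2}(q)$ satisfy $-\log L_2<(x-q)\cdot\nu'<-1/L_2$. Then $x_n\ge1$, $|x'|\le L_1$, and
$$\Psi(x)-\Psi(q)\le-1/L_2+4L_2^2/L_1<0 .$$
By the choice of $q$, we have $u(x)>0$. So Lemma 2.4 applies to $-u$ at $q$, in the direction $\nu'$, with parameter $L_2$. With $h=\frac12\log L_3$, it gives
$$u<0\quad\text{in }\{|x'-q'|\le L_3/2,\ |x_n-q_n-h|\le h/2\}.$$

*The contradiction.* Consider the cylinder
$$G=\{|x'-q'|<L_3/4,\ -h<x_n<q_n+h\},$$
and let $\mathcal A$ be the area of its base. On its top and bottom, $d\ge h/2$. Choose $\delta$ so that $\sigma=h/8$. Then $\delta=r^{-c}$, with $c$ independent of $\beta$.

By Lemma 3.1, $K_\sigma$ contains a neighborhood of the top and of the bottom of $G$. By (4.1), it misses a neighborhood of $G\cap\{x_n=1\}$. Slicing by vertical lines gives $P(K_\sigma\cap G)\ge4\mathcal A$. The height of $G$ is at most $4r^\beta$, so (3.6) yields
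$$4\mathcal A\le2\mathcal A+Cr^\beta(L_3^{-1}+\delta)\mathcal A .$$
This is false if $\beta$ is small and $r$ is large. ∎

## 5. Blow-downs minimize perimeter

Let $D=\operatorname{dist}(\cdot,\Sigma)$.

**Proposition 5.1.** *Let $\varepsilon\in(0,1)$, and let $R$ be sufficiently large depending on $\varepsilon$. If $B_R(z)$ contains a ball of radius $\varepsilon R$ disjoint from $\Sigma$, then*
$$|B_R(z)\cap\{D\le\log^2R\}|\le\varepsilon R^n .$$

*Proof.* Take $z=0$ and $\delta=R^{-3}$, so that $\sigma=3C_1\log R$. Let $\mathcal T=(\mathcal S^+\cup\mathcal S^-)\cap B_{2R}$. By (3.7), $|\mathcal T|\le CR^{n-1}$.

Let $\mathfrak r(y)$ be the supremum of those $r\le R$ for which $\Sigma\cap B_r(y)$ lies in a slab of width $2$. This function is 1-Lipschitz, and $\mathfrak r\ge\min(D,R)$. Fix a large integer $J=J(\varepsilon)$, and consider the $J$ scales $s=R^{(\beta/4)^i}$, $1\le i\le J$. For large $R$ the corresponding sets
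$$\mathcal T_s=\mathcal T\cap\{s^{\beta/2}\le\mathfrak r\le6s\}$$
are pairwise disjoint. Fix one of these scales with $|\mathcal T_s|\le CR^{n-1}/J$.

Let $Z=B_R\cap\{s\le\mathfrak r\le2s\}$. We claim that
$$|\mathcal T_s\cap B_{4s}(y_0)|\ge cs^{n-1}\qquad\text{for all }y_0\in Z. \tag{5.1}$$
Since $\mathfrak r(y_0)\ge s$, some ball $B_{s/4}(y_1)$ with $|y_1-y_0|=s/2$ misses $\Sigma$. By symmetry, assume $u<0$ there. Since $D(y_0)\le2s$, we have $s/9\le\rho^-\le3s$ on $\overline B_{s/8}(y_1)$. So for some integer $j$, the set
$$A=\overline B_{s/8}(y_1)\cap\{j\le\rho^-\le j+1\}$$
has measure at least $cs^{n-1}$.

The set $A^*$ of Lemma 3.4 lies in $\mathcal S^-\cap B_{4s}(y_0)$, and $|A^*|\ge cs^{n-1}$. Let $z\in A^*$, with associated points $y$ and $p$. By (3.3), Proposition 4.1 applies with $r=\rho^-(y)$. Therefore
$$6s\ge\mathfrak r(z)\ge\mathfrak r(p)-5\sigma\ge(s/9)^\beta-5\sigma\ge s^{\beta/2}.$$
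Thus $A^*\subset\mathcal T_s$, which proves (5.1).

Apply (5.1) at the points of a maximal $8s$-separated subset of $Z$. This gives
$$|Z|\le Cs|\mathcal T_s|\le CsR^{n-1}/J .$$
Hence $\zeta=\min\{1,(2-\mathfrak r/s)^+\}$ satisfies $\int_{B_R}|\nabla\zeta|\le CR^{n-1}/J$. By hypothesis, $\zeta$ vanishes on a ball of radius $\varepsilon R/2$ in $B_R$. The Poincaré inequality gives
$$|B_R\cap\{\mathfrak r\le s\}|\le\int_{B_R}\zeta\le C\varepsilon^{-n}R^n/J\le\tfrac12\varepsilon R^n$$
if $J$ is large.

Finally, $B_R\cap\{\mathfrak r>s\}$ is covered by $C(R/s)^n$ balls $B_{s/2}(y)$ with $\mathfrak r(y)>s$. In each of them, $\{D\le\log^2R\}$ has measure at most $Cs^{n-1}\log^2R$. The total is at most $CR^ns^{-1}\log^2R=o(R^n)$. ∎

We use the following classical facts about locally perimeter-minimizing sets $E\subset\mathbb R^n$; see [G]. We take the open representative whose boundary is the support of the perimeter measure. We call $E$ *nontrivial* if $\partial E\ne\emptyset$.

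* **(M1)** We have $P(E;B_r(x))\asymp r^{n-1}$ for $x\in\partial E$. Hence the $\varepsilon$-neighborhood of $\partial E$ has measure $O(\varepsilon)$ in $B_1$. So there is a dimensional constant $\varepsilon_n>0$ such that some point of $B_1$ has distance at least $2\varepsilon_n$ from $\partial E$.
* **(M2)** A nontrivial $E$ has a nontrivial minimizing tangent cone at infinity. If this cone is a half-space, so is $E$.
* **(M3)** A nontrivial $E$ that contains a half-space is a half-space.
* **(M4)** Nontrivial minimizing cones are half-spaces for $n\le7$. For $n=8$ they are smooth away from the vertex.

**Proof of Theorem 2(i).** Let $u_k=u(z_k+R_k\,\cdot)$.

*Step 1: suppose that some fixed ball contains no zero of any $u_k$.* Take $\delta=R_k^{-3}$ and $E_k^\pm=(K_\sigma^\pm-z_k)/R_k$. By (3.7), along a subsequence $E_k^\pm\to E^\pm$ in $L^1_{\rm loc}$. The limits are disjoint up to a null set.

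By Lemma 3.1, $K_\sigma^+\cup K_\sigma^-$ contains $\{D>2\sigma\}$. Apply Proposition 5.1 in $B_{MR_k}(z_k)$, for any large $M$ and any small $\varepsilon$. It shows that $E^+\cup E^-$ has full measure.

By (3.6) and lower semicontinuity, $P(E^\pm\cap G)\le P(G)$ for all bounded $G$. Let $E=E^-$, and let $E'\triangle E\Subset B$ for some ball $B$. Test the inequality for $E^-$ with $G=(E\cup E')\cap B$, and the inequality for $E^+$ with $G=B\setminus(E\cap E')$. The contributions on $\partial B$ cancel, and we obtain
$$P(E;B)\le P(E\cup E';B),\qquad P(E;B)\le P(E\cap E';B).$$
Adding these and using submodularity gives $P(E;B)\le P(E';B)$. So $E$ is minimizing.

Suppose $x_k\to x$ and $u_k(x_k)\ge0$. Then (3.8) gives $|B_r(x)\setminus E|\ge cr^n$ for all $r>0$, so $x\notin E$. Thus $u_k<0$ on each compact subset of $E$ for large $k$. Lemma 2.3(i) then gives $u_k\to-1$ locally uniformly in $E$. The same argument applies to $-u$ in $\mathbb R^n\setminus\overline E$.

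*Step 2: such a ball exists along a subsequence.* Let
$$m_k(z)=R_k^{-1}\max_{\overline B_{R_k}(z)}D .$$
It suffices to show that $m_k(z_k)\ge\varepsilon_n$ for large $k$. Each $m_k$ is continuous, and it is unbounded by (A). If the assertion fails, then along a subsequence there are points $z_k'$ with $m_k(z_k')=\varepsilon_n$. Step 1 applies to the centers $z_k'$, along a further subsequence. Its conclusion and (M1) give $\liminf m_k(z_k')\ge2\varepsilon_n$, a contradiction. ∎

## 6. Improvement of flatness

Translate so that $u(0)=0$. We say that $u$ is *$(h,R)$-flat* if, for some unit vector $\nu$,
$$u<0\ \text{ in }B_R\cap\{x\cdot\nu<-h\},\qquad u>0\ \text{ in }B_R\cap\{x\cdot\nu>h\}.$$
The vector $\nu$ may be orthogonal to $e$.

**Proposition 6.1.** *There is $\eta=\eta(n)\in(0,\frac18)$ with the following property. For each $h_0>0$ there is $\varepsilon_0>0$ such that, if $u$ is $(h,R)$-flat with $h\ge h_0$ and $h/R\le\varepsilon_0$, then $u$ is $(\eta h/2,\eta R)$-flat.*

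*Proof.* Suppose that $u$ is $(h,R)$-flat along a sequence with $h\ge h_0$ and $h/R\to0$. It suffices to prove the conclusion along a subsequence. We omit the index, and use coordinates in which $\nu=e_n$. We may assume that these coordinate frames converge.

*Step 1: two limit functions.* Let $\delta=R^{-3}$, $I^\pm=\pm(\frac18,\frac14)$ and $\Omega^\pm=B'_{1/4}\times I^\pm$, where $B'$ denotes a ball in $\mathbb R^{n-1}$. Define
$$v^-(Y)=\frac{RY_n+\rho^-(RY)}h\ \text{ on }\Omega^-,\qquad v^+(Y)=\frac{RY_n-\rho^+(RY)}h\ \text{ on }\Omega^+ .$$
For $y\in R\,\Omega^\pm$, flatness gives $\big|D(y)-|y_n|\big|\le h$. Lemma 3.1 gives $0\le D(y)-\rho^\pm(y)=o(1)$. So $|v^\pm|\le1+o(1)$.

By Lemma 3.2, $\mp\Delta v^\pm\le C\delta R^2/h\to0$. Along a subsequence, $v^\pm\to V^\pm$ in $L^1_{\rm loc}$, where $V^-$ is superharmonic and $V^+$ is subharmonic.

Since $\rho^\pm\le D$, each $p\in\Sigma\cap B_R$ with $|p'|<R/4$ satisfies
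$$v^-(p'/R,a^-)\le p_n/h\le v^+(p'/R,a^+)\qquad\text{for all }a^\pm\in I^\pm. \tag{6.1}$$
Every vertical line over $B'_{R/4}$ contains such a point. Hence $V^-(Y',a^-)\le V^+(Y',a^+)$ for a.e. $(Y',a^-,a^+)$.

*Step 2: equality holds a.e.* Suppose not. Then there are Lebesgue points $(Y_0',a^\pm)$ of $V^\pm$ and numbers $\alpha^\pm$ with
$$V^-(Y_0',a^-)<\alpha^-<\alpha^+<V^+(Y_0',a^+).$$
Fix a small $\tau>0$, and let $Z^\pm=\overline{B'_\tau(Y_0')}\times[a^\pm-\tau,a^\pm+\tau]$. Far along the sequence, $v^-\le\alpha^-$ on at least nine tenths of $Z^-$, and $v^+\ge\alpha^+$ on at least nine tenths of $Z^+$.

Let $\mathcal A=|B'_{\tau R}|$. The oscillation of $\rho^-$ on $RZ^-$ is $2\tau R+o(R)$. So for some integer $j\asymp R$, the set
$$A=R\big(Z^-\cap\{v^-\le\alpha^-\}\big)\cap\{j\le\rho^-\le j+1\}$$
has measure at least $0.8\mathcal A$. Lemma 3.4 gives $|A^*|\ge0.7\mathcal A$.

Let $z\in A^*$, with associated points $y$ and $p$. By (3.3), $|p-y|\le|y_n|+\alpha^-h+o(1)$. In particular $p\in B_R$. Since $u(p)\ge0$, we obtain
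$$-h\le p_n\le\alpha^-h+o(1),\qquad|p'-y'|\le C\sqrt{hR}. \tag{6.2}$$
As $|z-p|\le5\sigma$, it follows that $|z'-y'|+|z_n|=o(R)$, uniformly in $z$.

Suppose that $\tilde z=z-me_n$ also lies in $A^*$, with $m>0$. Then $m=o(R)$, and
$$1\ge\rho^-(\tilde z)-\rho^-(z)\ge|z-y|-|\tilde z-y|\ge(1-o(1))\,m .$$
So the vertical sections of $A^*$ have length at most $1+o(1)$. The projection of $A^*$ to $\mathbb R^{n-1}$ therefore has measure at least $0.6\mathcal A$. It lies in the ball $B'_{\tau R+o(R)}(RY_0')$, which has measure $(1+o(1))\mathcal A$.

The same construction for $\rho^+$ gives a second subset of this ball with measure at least $0.6\mathcal A$. The two projections intersect. We thus obtain $y,p$ as above, and a point $q$, such that
$$u(q)\le0,\qquad|q'-p'|\le10\sigma,\qquad c_*h\le q_n-p_n\le2h, \tag{6.3}$$
where $c_*=(\alpha^+-\alpha^-)/2$. By (6.2), the vector $\nu_p=(p-y)/|p-y|$ satisfies $|\nu_p-e_n|\le C\sqrt{h/R}$. Passing to a subsequence, one of two cases occurs.

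*Case $h\le\sigma^2$.* Then $|q-p|\le C\log^2R$ and $(q-p)\cdot\nu_p\ge c_*h_0-o(1)$. Proposition 4.1, with $r=\rho^-(y)\asymp R$, gives $u(q)>0$. This contradicts (6.3).

*Case $h>\sigma^2$.* Then $h\to\infty$ and $\sigma/h\to0$. Apply Theorem 2(i) to $u(p+h\,\cdot)$, and let $E$ be the limit set. We have $u<0$ in $B_{\rho^-(y)}(y)$, and the rescalings of these balls converge to $\{x_n<0\}$. So $E\supset\{x_n<0\}$. Also $0\notin E$, because $u(p)\ge0$. By (M3), $E=\{x_n<0\}$. But by (6.3), $(q-p)/h$ accumulates at a point of $\{x_n>0\}$, while $u(q)\le0$. This contradicts Theorem 2(i).

*Step 3: conclusion.* By Step 2, both $V^-$ and $V^+$ agree a.e. with a single function $V(Y')$. It is both superharmonic and subharmonic, hence harmonic, and $|V|\le1$.

The mean value inequalities on balls of radius $\frac1{32}$, together with the $L^1_{\rm loc}$ convergence, give
$$v^-(Y',-\tfrac3{16})\ge V(Y')-o(1),\qquad v^+(Y',\tfrac3{16})\le V(Y')+o(1),$$
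uniformly for $|Y'|\le\frac18$. By (6.1), the set $\Sigma\cap B_R\cap\{|x'|\le R/8\}$ lies within $o(h)$ of the graph $x_n=hV(x'/R)$. In particular $V(0)=0$. By flatness, $u$ is positive above this neighborhood of the graph and negative below it.

Choose $\eta(n)$ so that $|V(Y')-\nabla V(0)\cdot Y'|\le C\eta^2\le\eta/4$ on $B'_\eta$. Then, far along the subsequence, $u$ is $(\eta h/2,\eta R)$-flat in the direction of $\big(-\frac hR\nabla V(0),1\big)$. ∎

**Proof of Theorem 2(ii).** Translating so that $u(0)=0$ does not change the blow-down. So $u$ is $(h_k,R_k)$-flat for some $h_k\ge1$ with $h_k/R_k\to0$.

Fix $h_0\in(0,1)$. For large $k$, apply Proposition 6.1 repeatedly until the height first drops below $h_0$. This is allowed, because each step halves the ratio of height to radius. The final height is at least $\eta h_0/2$. So the final radius is at least $\eta h_0R_k/(2h_k)$, which tends to infinity.

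Thus $u$ is $(h_0,R)$-flat for all $h_0,R>0$. By compactness of the sphere, there is $\nu$ with $u<0$ in $\{x\cdot\nu<0\}$ and $u>0$ in $\{x\cdot\nu>0\}$. Lemma 2.3(ii) with $T\to\infty$ gives $u\le g(x\cdot\nu)$. Its counterpart for $-u$ gives $u\ge g(x\cdot\nu)$. ∎

## 7. Proof of Theorem 1

Assume $u(0)=0$, and let $E$ be a blow-down with $z_k\equiv0$. By Theorem 2(i), $E$ is minimizing and $0\in\partial E$. Monotonicity gives $E-\tau e\subset E$ for $\tau>0$. A tangent cone $\mathcal C$ of $E$ at infinity has the same property. By (M2) and Theorem 2(ii), it suffices to show that $\mathcal C$ is a half-space.

For $n\le7$ this is (M4). For $n=8$ we recall the classical argument. The link $\Gamma=\partial\mathcal C\cap S^7$ is a smooth closed minimal hypersurface. It is connected, because any two such hypersurfaces in a sphere intersect (Frankel's theorem). Let $\nu$ be the outer normal of $\mathcal C$, and let $A_\Gamma$ be the second fundamental form of $\Gamma$. The function $\nu\cdot e\ge0$ is a Jacobi field, homogeneous of degree zero. So
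$$\Delta_\Gamma(\nu\cdot e)+|A_\Gamma|^2\,\nu\cdot e=0 .$$

If $\nu\cdot e\equiv0$, then $\mathcal C$ is invariant under translations along $e$. It is then smooth at the vertex too, and hence is a half-space. Otherwise $\nu\cdot e>0$ by the strong maximum principle. Integrating over $\Gamma$ gives $A_\Gamma\equiv0$, and again $\mathcal C$ is a half-space. ∎
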